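\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed,fullpage,enumitem,hyperref}

\newcommand{\E}{{\mathbf E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Bin}{\operatorname{Bin}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\top}{\mathsf T}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Affine Equivariant Estimators with a Positive Breakdown Point\\ Are NP-Hard to Compute}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
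\maketitle

\begin{abstract}
Let $N$ points in $\R^d$ be in general position, and let an adversary replace an $\eps$ fraction of them. Estimators that commute with affine maps and stay bounded for $\eps$ close to $1/2$ have been known since the early 1980s, but no polynomial time algorithm is known for any of them. We show that this is unavoidable. Fix $\eps>0$ and the ratio $N/d$. Unless $\mathsf{NP}=\mathsf{RP}$, no affine equivariant estimator of location or scatter that runs in polynomial time tolerates an $\eps$ fraction of outliers, even if its error may be exponential in the bit size of the clean sample. In linear regression the same holds with the classical definition of breakdown and no quantitative requirement. Under the randomized exponential time hypothesis, the tolerable fraction cannot stay above
\[
d^{-c/\log\log d}
\]
for any polynomial sample size, where $c>0$ is an absolute constant.

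The main step is a proof that decoding is NP-hard well inside the radius of uniqueness: it is hard to solve a linear system all of whose maximal minors are nonzero when an $\eps$ fraction of the equations is corrupted. The same argument shows that it is hard to decode a binary linear code of relative distance $1/2-\eps$ from an $\eps$ fraction of errors.
\end{abstract}

\section{Affine equivariant estimation of location and scatter}

A robust estimator can be judged in two ways. In the approach of Huber \cite{Hub64}, the clean data follow a model and one asks for the smallest error under contamination. For a Gaussian sample of size $N$ with covariance $\Sigma$, in which an $\eps$ fraction of the points is replaced, Minasyan and Zhivotovskiy \cite{MZ23} found the optimal Euclidean error of mean estimation. At confidence level $1-\delta$ it is of order
\[
\sqrt{\frac{\operatorname{Tr}(\Sigma)}{N}}+\sqrt{\frac{\|\Sigma\|\log(1/\delta)}{N}}+\eps\sqrt{\|\Sigma\|},
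\]
and they proved an analogous result for the covariance. Their estimators take exponential time, as do the Tukey median and the Stahel--Donoho estimator that motivate them. They close by asking what efficient estimators can achieve, and how much of the Gaussian assumption is needed.

The second criterion, the \emph{breakdown point} \cite{Ham71,DH83}, is what remains when the model is dropped altogether: how many points can be replaced before the estimate becomes unbounded? For the coordinatewise and geometric medians the answer is about one half. These estimators depend on the choice of coordinates, however, and ignore the shape of an anisotropic sample. Classical theory therefore also requires \emph{affine equivariance}. Affine equivariant M-estimators break down at a fraction of order $1/d$ \cite{Mar76}. Stahel \cite{Sta81}, Donoho \cite{Don82} and Rousseeuw \cite{Rou84,Rou85} then found equivariant estimators whose breakdown point is close to $1/2$ at every sample in general position with $N\gg d$. All known ways to compute them take time exponential in $d$. Whether some other estimator combines the two properties with feasible computation has been discussed ever since; see \cite{RL87,HO02,Ber06,HM13}. We show that the answer is negative.

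Some definitions are needed. A sample $X=(x_1,\dots,x_N)$ in $\R^d$ is in \emph{general position} if every $d+1$ of its points are affinely independent. An \emph{$\eps$-contamination} of $X$ is a sample that differs from $X$ in at most $\eps N$ points. A location estimator $T$ and a scatter estimator $V$ are \emph{affine equivariant} if
\[
T(LX)=L(T(X)),\qquad V(LX)=L_0V(X)L_0^\top
\]
for every invertible affine map $L$ with linear part $L_0$. We only use rational samples and rational maps, and we write $\size(X)$ for the number of bits in $X$.

The estimator is \emph{$\eps$-resistant} if there is a polynomial $p$ such that, for every $X$ in general position and every $\eps$-contamination $X'$ of $X$,
\begin{equation}\label{eq:resist}
\|T(X')\|\le 2^{p(\size X)},\qquad\text{respectively}\qquad 2^{-p(\size X)}I_d\preceq V(X')\preceq 2^{p(\size X)}I_d .
\end{equation}
This says that the breakdown point exceeds $\eps$, with a very generous bound on the bias. Section~\ref{sec:def} verifies \eqref{eq:resist} for a classical estimator and explains why some bound is necessary. The estimator is \emph{efficient} if its value at any sample $X'$ can be computed to accuracy $2^{-s}$ in time polynomial in $\size(X')+s$. Throughout, $N=N(d)>d$ and $\eps=\eps(d)\in(0,1/2)$ are computable in time $\poly(d)$, and an estimator is defined for all large $d$.

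\begin{theorem}[Hardness of a positive breakdown point]\label{thm:main}
There is an absolute constant $c>0$ such that the following holds. Assume that there is an efficient, affine equivariant and $\eps$-resistant estimator of location, or of scatter.
\begin{enumerate}[label=(\alph*)]
\item If $\eps$ and $N/d$ are constants, then $\mathsf{NP}=\mathsf{RP}$.
\item If $N\le\poly(d)$ and $\eps\ge\exp(-(\log d)^{1-\eta})$ for a fixed $\eta\in(0,1)$, then $\mathsf{NP}$ has randomized algorithms running in quasi-polynomial time.
\item If $N\le\poly(d)$ and $\eps\ge d^{-c/\log\log d}$, then 3-SAT with $n$ variables has a randomized algorithm running in time $\exp(O(\sqrt n))$.
\end{enumerate}
\end{theorem}

The theorem concerns all estimators at once. It assumes nothing about an objective function, continuity, consistency, or invariance under permutations of the sample. The contrast with the Gaussian case is sharp. There, polynomial time algorithms tolerate a constant $\eps$ with a dimension-free error in the Mahalanobis norm \cite{DKK16}. By Theorem~\ref{thm:main}, the distributional assumptions behind such algorithms cannot be replaced by general position, which is all that the classical estimators need.

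\begin{remark}
Equivariance is used only to make the guarantee affine invariant. The proof for location applies to any efficient algorithm that, on every $\eps$-contamination of every affine image $LX$, returns a point within Mahalanobis distance $2^{p(\size X)}$ of the mean of $LX$. Here the distance is measured with the covariance of $LX$.
\end{remark}

\paragraph{Notation.} The letters $c,C$ denote positive absolute constants, and $[k]=\{1,\dots,k\}$. The norm $\|\cdot\|$ is Euclidean for vectors and is the operator norm for matrices. The \emph{nullity} of a set of columns is its cardinality minus its rank. We write $\Bin(\nu)$ for the binomial distribution with $\nu$ trials and success probability $1/2$. For $I=(i_1,\dots,i_J)$ we put $z_I=z_{i_1}\cdots z_{i_J}$.

\paragraph{Related literature.} Bernholt \cite{Ber06} proved that several specific high breakdown estimators are NP-hard to compute. This leaves open the existence of other estimators with the same guarantee. Hardt and Moitra \cite{HM13} proved hardness of robust subspace recovery under the small set expansion hypothesis, and Hopkins and Li \cite{HL19} used that hypothesis to give barriers for robust mean estimation under moment conditions. For Gaussian data there are statistical query lower bounds, which concern the size of the error and not its boundedness \cite{DKS17}.

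It is NP-hard to satisfy even a small fraction of a real linear system in which a $1-\eps$ fraction of the equations is satisfiable \cite{GR09}; see also \cite{AK95}. The systems of \cite{GR09} have three variables in each equation. They are far from general position, so the breakdown point promises nothing about them. Khachiyan's instances \cite{Kha95} are close to general position, but the planted hyperplane contains only one point more than any hyperplane can. We need both features together: almost all points lie on one hyperplane, and within it they are in general position.

\section{Regression and unique decoding}

Theorem~\ref{thm:main} rests on the following result about linear systems.

\begin{theorem}[Hardness of decoding in general position]\label{thm:decode}
There are an absolute constant $C$ and a randomized algorithm with the following property. The input is a 3-CNF formula $\varphi$ with $n\ge C$ variables, a number $\eps\in(0,1/2)$, and integers $N>d$ with
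\begin{equation}\label{eq:param}
\log d\ge C\log n\cdot\log\left(\frac{\log(3N/d)}{\eps}\right).
\end{equation}
In time $\poly(N)$ the algorithm outputs $A\in\Z^{N\times d}$, $y\in\Z^N$, and an affine map from $\Q^d$ to $\Q^n$. If $\varphi$ is satisfiable, then with probability at least $n^{-C}$:
\begin{enumerate}[label=(\roman*)]
\item every $d$ rows of $A$ are linearly independent;
\item there is $\beta\in\{0,1\}^d$ such that $y-A\beta$ has at most $\eps N$ nonzero entries;
\item the affine map sends $\beta$ to a satisfying assignment of $\varphi$.
\end{enumerate}
\end{theorem}

By (i), the vector $\beta$ is identifiable as soon as $2\eps N\le N-d$. Theorem~\ref{thm:decode} shows that it is hard to find even when the number of errors is an arbitrarily small constant fraction of this threshold. Passing to a parity check matrix, one sees that sparse recovery stays NP-hard under the spark condition of Donoho and Elad \cite{DE03}.

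A regression estimator $\widehat\beta$ is \emph{regression and scale equivariant} if
\[
\widehat\beta(A,t(y-A\gamma))=t\bigl(\widehat\beta(A,y)-\gamma\bigr)\qquad\text{for all }\gamma\text{ and all }t>0.
\]
Its breakdown point exceeds $\eps$ if it stays bounded under replacement of at most $\eps N$ observations, at every $(A,y)$ with $A$ satisfying (i). No bound such as \eqref{eq:resist} is needed here.

\begin{corollary}[Regression]\label{cor:reg}
Conclusions (a), (b) and (c) of Theorem~\ref{thm:main} also hold if there is an efficient regression and scale equivariant estimator with breakdown point greater than $\eps$. It suffices that the estimator tolerates corrupted responses.
\end{corollary}

Our argument also works over finite fields. Dumer, Micciancio and Sudan \cite{DMS03} proved hardness of decoding up to any fraction of the minimum distance greater than $1/2$. We are not aware of an earlier NP-hardness result for a smaller fraction.

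\begin{theorem}[Binary codes]\label{thm:binary}
Fix $\eps\in(0,1/6)$. Unless $\mathsf{NP}=\mathsf{RP}$, no polynomial time algorithm finds the nearest codeword, given a generator matrix of a binary linear code with relative distance at least $1/2-\eps$ and a word at relative distance at most $\eps$ from the code.
\end{theorem}

We now describe the reduction behind Theorem~\ref{thm:decode}. Its constants are not optimized.

\begin{framed}
Take $k=2n+n^{123}$ variables $z_1,\dots,z_k$. They form $n$ \emph{literal blocks} of size two, with one variable for each literal of $\varphi$, and $n$ \emph{padding blocks} of size $n^{122}$. Draw $H\in\Z^{12n\times k}$ and $b\in\Z^{12n}$ with independent entries. The entries are $\Bin(n^2)$ in the literal columns, $\Bin(n^4)$ in the padding columns, and $\Bin(n^3+n^5)$ in $b$. Draw $w\in[2k]^k$ and $\theta\in[4nk]$ uniformly. Let $\cP$ consist of the following polynomials:
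\begin{enumerate}[itemsep=0pt]
\item $z_i^2-z_i$ for all $i$, and the sum of each block minus one;
\item for each clause, the product of the variables of the negations of its literals;
\item the coordinates of $Hz-b$, and $\langle w,z\rangle-\theta$.
\end{enumerate}
With noticeable probability $\cP$ has exactly one zero $z^*$. The unknown vector $\beta$ lists the values at $z^*$ of certain monomials of low degree. Each observation asserts that a random polynomial $f$ vanishes at $z^*$. Since $z^*$ is sparse, $f$ can be chosen so that the assertion is usually true.
\end{framed}

Several ingredients come from earlier work. The equations $Hz=b$ form a locally dense gadget in the sense of \cite{Mic01,DMS03}. Tensor codes were used for the minimum distance problem by Austrin and Khot \cite{AK14}. The closest precedent is the work of Bhattiprolu, Guruswami, Lee and Ren \cite{BGLR25}, who combine tensor codes with the kernel of a random matrix and bounds on the supports of its subspaces. Lemma~\ref{lem:flat} below is a simple case of the flat extension principle for moments \cite{CF96}, and ranks of moment matrices are used for hardness in \cite{GRT26}. The new point is Lemma~\ref{lem:growth}. It separates the planted solution from \emph{every} other solution of the linearized system by an arbitrarily large factor. The usual amplification by tensor powers does not do this, because the planted word can be tensored with any other word.

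\section{Sparse moment functionals}

In this section $\F$ is any field, $k\ge 4n$, and $\rho=123$. A set $\cP\subset\F[z_1,\dots,z_k]$ of polynomials of degree at most three is \emph{admissible} if it satisfies two conditions.
\begin{enumerate}[label=(S\arabic*)]
\item It contains all $z_i^2-z_i$ and has exactly one common zero $z^*\in\F^k$. This zero has exactly $2n$ nonzero coordinates.
\item It contains the coordinates of $Hz-b$, where every set of at most $6n$ columns of $H$ has nullity at most $\rho$.
\end{enumerate}
Fix an admissible $\cP$. A \emph{functional of order $r$} is a linear map $\psi$ from polynomials of degree at most $r$ to $\F$ such that $\psi(pq)=0$ whenever $p\in\cP$ and $\deg p+\deg q\le r$. One example is the evaluation $\ev(q)=q(z^*)$. We call $\psi$ \emph{spurious} if it is not a multiple of $\ev$. In particular, a spurious functional is nonzero.

If $\psi$ has order $r\ge1$, then $\psi_i(q)=\psi(z_iq)$ defines a functional of order $r-1$. Iterating, we obtain $\psi_I(q)=\psi(z_Iq)$ for tuples $I$.

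\begin{lemma}[Functionals with small support]\label{lem:flat}
Let $\psi$ have order $r\ge\rho+3$. If $\psi_i\ne0$ for at most $6n$ indices $i$, then $\psi$ is a multiple of $\ev$.
\end{lemma}

\begin{proof}
Put $U=\{i:\psi_i\ne0\}$. Let $\mathcal N$ be the linear space of affine forms $\ell$ such that $\psi(\ell q)=0$ for all $q$ of degree at most $r-1$. It contains $z_i$ for $i\notin U$ and the coordinates of $Hz-b$. Hence it contains the coordinates of $H_Uz_U-b$, where $H_U$ consists of the columns indexed by $U$.

Choose a basis of the column space of $H_U$ among these columns, and let $F\subset U$ index the remaining ones. By (S2), $|F|\le\rho$. Applying a left inverse of the basis columns, we find affine forms $\ell_1,\dots,\ell_k$ in the variables $z_F$ such that
\[
z_i-\ell_i\in\mathcal N\quad\text{for all }i,\qquad \ell_i=z_i\quad\text{for }i\in F .
\]
Write $\ell=(\ell_1,\dots,\ell_k)$. Replacing the factors of a monomial one at a time shows that $\psi(P)=\psi(P\circ\ell)$ for every polynomial $P$ of degree at most $r$.

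For $\alpha\in\{0,1\}^F$, let $\delta_\alpha$ be the multilinear polynomial in $z_F$ that equals one at $\alpha$ and zero elsewhere on $\{0,1\}^F$. Its degree is at most $\rho$. The polynomial $P\circ\ell-\sum_\alpha P(\ell(\alpha))\delta_\alpha$ has degree at most $r$ and vanishes on $\{0,1\}^F$. Lowering exponents one step at a time writes it as a combination of terms $(z_i^2-z_i)q$ with $\deg q\le r-2$. Therefore
\begin{equation}\label{eq:atoms}
\psi(P)=\sum_{\alpha\in\{0,1\}^F}\psi(\delta_\alpha)\,P(\ell(\alpha))\qquad\text{whenever }\deg P\le r .
\end{equation}
Apply \eqref{eq:atoms} to $P=p\,\delta_\alpha$ with $p\in\cP$, which has degree at most $\rho+3$. Since $\ell_i=z_i$ on $F$, this gives $0=\psi(\delta_\alpha)\,p(\ell(\alpha))$. Thus $\ell(\alpha)$ is a common zero of $\cP$ whenever $\psi(\delta_\alpha)\ne0$, and by (S1) it equals $z^*$. The claim now follows from \eqref{eq:atoms}.
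\end{proof}

The evaluation satisfies $\ev_I\neq0$ for exactly $(2n)^J$ tuples $I\in[k]^J$. For a spurious functional the count is exponentially larger.

\begin{lemma}[Growth of the support]\label{lem:growth}
If $\psi$ is spurious of order $J+\rho+2$, then $\psi_I$ is spurious for at least $(4n)^J$ tuples $I\in[k]^J$.
\end{lemma}

\begin{proof}
We use induction on $J$, the case $J=0$ being trivial. Let $J\ge1$. By Lemma~\ref{lem:flat}, more than $6n$ of the $\psi_i$ are nonzero. For at least $4n$ of these indices we have $z_i^*=0$.

For such an index, $\psi_i$ is spurious. Indeed, if $\psi_i=\lambda\ev$, then
\[
0=\psi(z_i^2-z_i)=\psi_i(z_i-1)=\lambda(z_i^*-1)=-\lambda,
\]
which contradicts $\psi_i\ne0$. Applying the induction hypothesis to each of these $\psi_i$ finishes the proof.
\end{proof}

We turn this gap into a random linear test. Fix $J\ge1$, $a\ge1$ and a finite set $S\subset\F$. Put
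\begin{equation}\label{eq:test}
m=\left\lceil a\left(\frac{k}{4n}\right)^{J}\right\rceil,\qquad f=\sum_{l=1}^m z_{I_l}q_l .
\end{equation}
Here the $I_l$ are uniform in $[k]^J$, the $q_l$ are polynomials of degree at most $\rho+2$ with coefficients uniform in $S$, and all choices are independent.

\begin{lemma}[The random test]\label{lem:test}
For every fixed spurious $\psi$ of order $J+\rho+2$,
\[
\Pr\bigl(f(z^*)\ne0\bigr)\le 2a\,2^{-J}\qquad\text{and}\qquad\Pr\bigl(\psi(f)=0\bigr)\le e^{-a}+\frac1{|S|}.
\]
\end{lemma}

\begin{proof}
Each $z_{I_l}$ is nonzero at $z^*$ with probability $(2n/k)^J$, and $m\le2a(k/4n)^J$. The union bound gives the first inequality.

By Lemma~\ref{lem:growth}, the probability that $\psi_{I_l}=0$ for all $l$ is at most $\exp(-m(4n/k)^J)\le e^{-a}$. Otherwise, conditionally on the tuples, $\psi(f)=\sum_l\psi_{I_l}(q_l)$ is a nonzero linear form in the random coefficients. It then vanishes with probability at most $1/|S|$.
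\end{proof}

\section{Auxiliary results}

We use the following three published results.
\begin{itemize}
\item \emph{Isolation by weights} \cite{MVV87}. If $Z\subset\{0,1\}^k$ is nonempty and $w$ is uniform in $[2k]^k$, then $\langle w,z\rangle$ has a unique minimizer on $Z$ with probability at least $1/2$.
\item \emph{Isolation by parities} \cite{VV86}. Let $Z\subset\F_2^k$ be nonempty. Draw $j\in[k+1]$ uniformly, and then $j$ uniformly random affine equations. With probability at least $c/k$, exactly one point of $Z$ satisfies them.
\item \emph{Lattice reduction} \cite{LLL82}. Given a rational positive definite matrix $Q$ of order $d+1$, one can find in polynomial time a nonzero $\Delta\in\Z^{d+1}$ such that $\Delta^\top Q\Delta\le2^d\,v^\top Qv$ for every nonzero $v\in\Z^{d+1}$.
\end{itemize}

The next identity is the reason for giving $H$ binomial entries.

\begin{lemma}\label{lem:binom}
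Let $W\sim\Bin(\nu-s)$ and $Y,Y'\sim\Bin(s)$ be independent, and let $\pi$ be the probability mass function of $\Bin(\nu)$. Then
\[
\sum_{j=0}^\nu\frac{\Pr(W+Y=W+Y'=j)}{\pi(j)}=\frac{\nu+1}{s+1}.
\]
\end{lemma}

\begin{proof}
The beta integral gives $1/\pi(j)=2^\nu(\nu+1)\int_0^1x^j(1-x)^{\nu-j}dx$. Also $\E\,x^W(1-x)^{\nu-s-W}=2^{s-\nu}$. Hence the sum equals
\[
2^s(\nu+1)\sum_{i=0}^s\Pr(Y=i)^2\int_0^1x^i(1-x)^{s-i}dx=\frac{\nu+1}{s+1}\sum_{i=0}^s\Pr(Y=i).\qedhere
\]
\end{proof}

\begin{lemma}[An admissible system over $\Q$]\label{lem:system}
Let $\varphi$ be satisfiable and let $n$ be large. With probability at least $1/(16nk)$, the system $\cP$ of Section~2 is admissible over $\Q$. In that case the literal blocks of $z^*$ encode a satisfying assignment.
\end{lemma}

\begin{proof}
We first check (S2), using an observation of Odlyzko \cite{Odl88}. Every entry of $H$ takes each value with probability at most $1/n$. A subspace of $\Q^{12n}$ of dimension at most $6n$ has $6n$ coordinates that determine the others on it. So a column of $H$ lies in any fixed such subspace with probability at most $n^{-6n}$.

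If a set of $6n$ columns has nullity greater than $123$, then $124$ of them lie in the span of the preceding ones. Since $k\le2n^{123}$, the probability that this happens for some set is at most
\[
k^{6n}\,2^{6n}\,n^{-6n\cdot124}\le(4/n)^{6n}.
\]
Nullity does not increase on subsets, so (S2) holds with probability $1-o(1)$.

Next fix a satisfying assignment. Let $Z_0$ be the set of vectors $z\in\{0,1\}^k$ that have a single one in each block and encode this assignment in the literal blocks. We show that some $z\in Z_0$ solves $Hz=b$. Put $\nu=n^3+n^5$. For every $z\in Z_0$, the vector $Hz$ has independent $\Bin(\nu)$ coordinates, just as $b$ does. Let $\Pi$ be their common probability mass function, and define
\[
\Gamma=\frac1{|Z_0|}\sum_{z\in Z_0}\frac{\mathbf 1(Hz=b)}{\Pi(b)} .
\]
Then $\E\Gamma=1$. Two independent uniform elements of $Z_0$ agree in $\tau$ padding blocks, where $\tau$ is binomial with $n$ trials and success probability $n^{-122}$. Applying Lemma~\ref{lem:binom} to each row with $s=(n-\tau)n^4$, we obtain
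\[
\E\Gamma^2=\E\left(\frac{\nu+1}{(n-\tau)n^4+1}\right)^{12n}.
\]
For $\tau\le n/2$ the ratio is at most $(1+n^{-2})/(1-\tau/n)\le\exp(n^{-2}+2\tau/n)$. For $\tau>n/2$ it is at most $2n^5$, and this case has probability at most $(2n^{-61})^n$. Therefore
\[
\E\Gamma^2\le e^{12/n}\,\E e^{24\tau}+(2^{13}/n)^n\le\exp\bigl(12/n+e^{24}n^{-121}\bigr)+(2^{13}/n)^n=1+o(1).
\]
By the Cauchy--Schwarz inequality, $\Pr(\Gamma>0)\ge1/\E\Gamma^2=1-o(1)$.

Thus, with probability at least $1/2$, condition (S2) holds and the polynomials of $\cP$ other than $\langle w,z\rangle-\theta$ have a common zero. Every such zero is a Boolean vector with $2n$ ones that encodes a satisfying assignment. With conditional probability at least $1/2$, the weight $\langle w,z\rangle$ has a unique minimizer among these zeros. The minimum lies in $[4nk]$, so it equals $\theta$ with probability $1/(4nk)$. This gives (S1).
\end{proof}

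\section{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{thm:decode}]
Draw $\cP$, and assume that it is admissible. By Lemma~\ref{lem:system}, it suffices to show that the remaining steps succeed with probability at least $1/2$. Put
\[
\eta=\left(\frac{d}{11N}\right)^2,\quad a=\log\frac2\eta,\quad S=\bigl[\lceil2/\eta\rceil\bigr],\quad J=\left\lceil\log_2\frac{20a}{\eps}\right\rceil,\quad r=J+\rho+2 .
\]
If $C$ is large enough, then \eqref{eq:param} implies $(k+1)^r\le d/2$. Hence there are at most $d/2$ monomials of degree at most $r$, and the number $m$ in \eqref{eq:test} is at most $\poly(N)$.

The functionals of order $r$ form a linear space, which Gaussian elimination computes in time $\poly(d)$. Since $\ev(1)=1$, we can choose monomials $u_0=1,u_1,\dots,u_D$ such that $\psi\mapsto(\psi(u_j))_{j=0}^D$ is an isomorphism from this space onto $\Q^{D+1}$. Here $D\le d/2$. Let $\psi_{(0)},\dots,\psi_{(D)}$ be the dual basis. Then
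\begin{equation}\label{eq:ev}
\ev=\psi_{(0)}+\sum_{j=1}^D\beta_j\psi_{(j)},\qquad\text{where }\beta_j=u_j(z^*)\in\{0,1\}.
\end{equation}
In particular, $z_i^*=\ev(z_i)$ is a known affine function of $\beta$, which gives (iii). Every nonzero combination of $\psi_{(1)},\dots,\psi_{(D)}$ vanishes at the constant polynomial, so it is spurious.

Draw independent tests $f_1,\dots,f_N$ as in \eqref{eq:test}, and set
\[
A_{ij}=\psi_{(j)}(f_i)\quad(1\le j\le D),\qquad y_i=-\psi_{(0)}(f_i).
\]
By \eqref{eq:ev}, $(A\beta-y)_i=f_i(z^*)$. By Lemma~\ref{lem:test}, this is nonzero with probability at most $\eps/10$. Markov's inequality gives (ii) with probability at least $9/10$.

Now fix $d$ rows and expose them one at a time. As long as their rank is less than $D$, some spurious functional in the span of $\psi_{(1)},\dots,\psi_{(D)}$ vanishes on all the tests exposed so far. By Lemma~\ref{lem:test}, the next row then fails to increase the rank with conditional probability at most $\eta$. A final rank less than $D$ requires more than $d/2$ such failures, so it has probability at most $2^d\eta^{d/2}$. Summing over all sets of $d$ rows gives
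\[
(eN/d)^d\,2^d\,\eta^{d/2}=(2e/11)^d\le2^{-d}.
\]
So, outside an event of this probability, every $d$ rows have rank $D$.

Finally, multiply $A$ and $y$ by a common denominator. Append to $A$ a further $d-D$ columns with independent entries uniform in $[2^{2N}]$, and append zeros to $\beta$. This preserves (ii) and (iii). A $d\times D$ matrix of rank $D$ can be completed to an invertible matrix. Hence each $d\times d$ minor of $A$ is a nonzero polynomial of degree at most $d$ in the new entries. By the Schwartz--Zippel lemma and the union bound, (i) fails with probability at most $d\,2^{-N}$.
\end{proof}

In the next two proofs we find a satisfying assignment of a satisfiable formula in time $\poly(N)$, with probability at least $n^{-C}/2$. Assignments can be checked, and any run that exceeds the time bound can be stopped. Repetition therefore gives an algorithm with one-sided error.

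It remains to choose $d$ so that \eqref{eq:param} holds. In the three cases of Theorem~\ref{thm:main} we take, respectively,
\begin{equation}\label{eq:choices}
d=n^{C'},\qquad \log d\asymp(C'\log n)^{1/\eta},\qquad \log d\asymp\sqrt n,
\end{equation}
where $C'$ is a large constant that may depend on the estimator. In cases (b) and (c), the last factor of \eqref{eq:param} is at most $\log(1/\eps)+\log\log d+O(1)$. So \eqref{eq:param} holds, provided that $c$ is small enough in case (c). The same is true with $3N$ and $\eps/3$ in place of $N$ and $\eps$.

\begin{proof}[Proof of Corollary \ref{cor:reg}]
Take $A,y,\beta$ from Theorem~\ref{thm:decode}, and put $e=y-A\beta$. For every $t>0$, the sample $(A,te)$ differs from $(A,0)$ in at most $\eps N$ responses. By (i), the vector
\[
\widehat\beta(A,te)=t\bigl(\widehat\beta(A,y)-\beta\bigr)
\]
stays bounded as $t\to\infty$. Hence $\widehat\beta(A,y)=\beta$. This is the classical exact fit argument \cite{RL87}. Rounding an approximation of $\widehat\beta(A,y)$ gives $\beta$, and (iii) gives the assignment.
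\end{proof}

Location is more delicate. One call to the estimator yields only one point near the hidden hyperplane, and different calls might all yield the same point. We use lattice reduction to force each call to give new information.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem~\ref{thm:decode} with $3N$ rows and contamination level $\eps/3$, and assume that (i)--(iii) hold. Let $g_i\in\Z^{d+1}$ be the $i$-th row of $A$ followed by $y_i$, and put $v=(-\beta,1)$. Call $i$ \emph{good} if $\langle g_i,v\rangle=0$. At most $\eps N$ indices are not good, and any $d$ of the vectors $g_i$ are linearly independent. Put $R=2^{d+2}(d+1)$.

\medskip\noindent\emph{Claim.} There is a known integer $M\le2^{\poly(N)}$ with the following property. Let $\Lambda\ge1$ be an integer, and let $\Delta\in\Z^{d+1}$ be not a multiple of $v$, with $\|\Delta\|^2\le R$. In time $\poly(N,\log\Lambda)$, with probability at least $1-2^{1-N}$, we can find $x\in\Q^{d+1}$ such that
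\begin{equation}\label{eq:query}
\|x\|\le M,\qquad\langle x,\Delta\rangle=1,\qquad|\langle x,v\rangle|\le1/\Lambda .
\end{equation}

\medskip\noindent\emph{Step 1: the sample given to the estimator.} Let $\mathcal A=\{x:\langle x,\Delta\rangle=1\}$. We identify $\mathcal A$ with $\R^d$ by deleting a coordinate $j$ with $\Delta_j\ne0$. This changes distances by a factor of at most $2^{\poly(N)}$.

The good rows orthogonal to $\Delta$ lie in a space of dimension $d-1$, so there are at most $d-1$ of them. Hence at least $N$ rows satisfy $\langle g_i,\Delta\rangle\ne0$. Choose $N$ such rows, renumber them, and put $x_i=g_i/\langle g_i,\Delta\rangle\in\mathcal A$.

Let $u$ be a combination of the vectors $\Delta_je_i-\Delta_ie_j$, $i\ne j$, with independent coefficients uniform in $[2^N]$. These vectors form a basis of $\Delta^\perp$, and $v$ is not a multiple of $\Delta$. So $\langle u,v\rangle$ is a nonzero integer with probability at least $1-2^{-N}$. Draw $\xi_1,\dots,\xi_N$ uniformly from $[2^{2N}]$. For a large integer $t$, define the sample
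\[
X_t=(x_i+\xi_iu/t)_{i=1}^N\subset\mathcal A .
\]

\medskip\noindent\emph{Step 2: an affine image of $X_t$ is a contamination of a fixed sample.} For the analysis only, define
\[
L_t\,x=x+(t-1)\frac{\langle x,v\rangle}{\langle u,v\rangle}\,u .
\]
This map preserves $\mathcal A$, has inverse $L_{1/t}$, and satisfies $\langle L_tx,v\rangle=t\langle x,v\rangle$. For good $i$ it sends $x_i+\xi_iu/t$ to $x_i+\xi_iu$, which does not depend on $t$.

The good $x_i$ lie in $v^\perp$, any $d$ of them are linearly independent, and $u\notin v^\perp$. It follows that any $d$ or fewer of the good vectors $x_i+\xi_iu$ are linearly independent. It also follows that the determinant of any $d+1$ of them is a nonzero linear form in $\xi$. With probability at least $1-2^{-N}$, none of these determinants vanishes. The good points $x_i+\xi_iu$ are then in general position in $\mathcal A$.

Complete them to a sample $X$ of $N$ points in general position. This can be done one point at a time within the grid $[2^{N+1}]^d$, since at most $2^N$ hyperplanes have to be avoided. Then $\size(X)\le\poly(N)$, the sample $X$ does not depend on $t$, and $L_tX_t$ is an $\eps$-contamination of $X$ for every $t$.

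\medskip\noindent\emph{Step 3: proof of the claim.} We first find a point $x\in\mathcal A$ with
\begin{equation}\label{eq:bounded}
\|L_tx\|\le M_0,\qquad\text{where }M_0\le2^{\poly(N)}\text{ does not depend on }t.
\end{equation}
For a location estimator, equivariance gives $L_tT(X_t)=T(L_tX_t)$, and \eqref{eq:resist} bounds the right-hand side. Since $\|L_t\|\le t\,2^{\poly(N)}$, it suffices to let $x$ approximate $T(X_t)$ with $\poly(N,\log t)$ bits of precision.

For a scatter estimator, consider the Mahalanobis distances between the points of $X_t$ with respect to $V(X_t)$. By equivariance, they equal the distances between the points of $L_tX_t$ with respect to $V(L_tX_t)$. By \eqref{eq:resist}, the latter are within a factor $2^{\poly(N)}$ of the Euclidean distances. So any two good points are within a known distance $M_1\le2^{\poly(N)}$.

The eigenvalues of $V(X_t)$ lie between $t^{-2}2^{-\poly(N)}$ and $2^{\poly(N)}$. Hence $\poly(N,\log t)$ bits of $V(X_t)$ suffice to compute these distances up to a factor $\sqrt2$. We can therefore find a point $x$ of $X_t$ that has more than $N/2$ sample points within distance $2M_1$. One of them is good, because $\eps<1/2$. This gives \eqref{eq:bounded}.

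In both cases, \eqref{eq:bounded} implies
\[
\|x\|\le M_0\bigl(1+\|u\|\|v\|\bigr)\le2^{\poly(N)},\qquad|\langle x,v\rangle|\le M_0\|v\|/t .
\]
Taking $t\ge(d+1)M_0\Lambda$ proves the claim.

\medskip\noindent\emph{Step 4: recovering $v$.} Fix $\Lambda=R+3(d+1)M^2+1$, and start from $Q_0=I_{d+1}$. In round $j=0,1,\dots,3(d+1)-1$, apply lattice reduction to $Q_j$ to obtain a vector $\Delta$. If dividing $\Delta$ by its last coordinate yields a satisfying assignment through (iii), stop. Otherwise $\Delta$ is not a multiple of $v$. In that case obtain $x$ from the claim and put
\[
Q_{j+1}=Q_j+\Lambda^2xx^\top .
\]
By \eqref{eq:query} and induction, $v^\top Q_jv\le d+1+j\le4(d+1)$. Hence $\|\Delta\|^2\le\Delta^\top Q_j\Delta\le R$, so the claim does apply. All the calls succeed with probability $1-o(1)$.

The Cauchy--Schwarz inequality gives $1=\langle x,\Delta\rangle^2\le R\,x^\top Q_j^{-1}x$. Consequently,
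\[
\frac{\det Q_{j+1}}{\det Q_j}=1+\Lambda^2x^\top Q_j^{-1}x\ge\frac{\Lambda^2}R\ge\Lambda .
\]
If the procedure never stopped, the final matrix would have determinant at least $\Lambda^{3(d+1)}$. But its norm is at most $1+3(d+1)M^2\Lambda^2<\Lambda^3$, a contradiction. So the procedure finds a satisfying assignment in time $\poly(N)$, and the choices \eqref{eq:choices} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:binary}]
We build an admissible system over $\F_2$. Use $n$ literal blocks and $n$ padding blocks of size $n^2$, so that $k\le2n^3$. Keep the polynomials in items 1 and 2 of Section~2. Add $z_iz_j$ for all distinct $i,j$ in the same block, which forces a single one in each block. Add the coordinates of $Hz-b$, where $H$ and $b$ are uniform over $\F_2$ with $h=n\lceil\log_2n\rceil$ rows.

A column lies in a fixed subspace of dimension at most $6n$ with probability at most $2^{6n-h}\le(64/n)^n$. As in Lemma~\ref{lem:system}, condition (S2) therefore fails with probability at most $(2k)^{6n}(64/n)^{124n}=o(1)$.

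Fix a satisfying assignment. The events $Hz=b$ for its $n^{2n}$ paddings are pairwise independent, and each has probability $2^{-h}\ge(2n)^{-n}$. By Chebyshev's inequality, one of them occurs with probability $1-o(1)$. Adding the random equations of \cite{VV86} makes the system admissible with probability at least $c/k$.

Take $S=\F_2$, $a=\log(2/\eps)$ and $J=\lceil\log_2(20a/\eps)\rceil$. Define $D$, $A$, $y$ and $\beta$ as in the proof of Theorem~\ref{thm:decode}, using $N=\lceil10(D+1)/\eps^2\rceil$ tests and appending no columns. All of this takes time $\poly(n)$. By Lemma~\ref{lem:test}, the vector $y-A\beta$ has relative weight at most $\eps$ with probability at least $9/10$.

For a fixed $\gamma\ne0$, the same lemma shows that each coordinate of $A\gamma$ is nonzero with probability at least $1/2-\eps/2$, independently. By Hoeffding's inequality and the union bound, all these codewords have relative weight at least $1/2-\eps$, except with probability $2^De^{-N\eps^2/2}\le e^{-5}$. Since $\eps<1/6$, the nearest codeword to $y$ is $A\beta$. It determines $\beta$, and hence a satisfying assignment.
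\end{proof}

\section{On the definition of resistance}\label{sec:def}

We check that condition \eqref{eq:resist} is met by classical estimators and that it cannot simply be omitted. Let $X$ be in general position, let at most $(N-d-1)/2$ of its points be replaced, and put $h=\lfloor(N+d+1)/2\rfloor$. Then at least $h$ clean points remain, and any $h$ points of the contaminated sample include $d+1$ clean ones. Below, \emph{bounded} means at most $2^{\poly(\size X)}$.

\paragraph{A high breakdown estimator.} The minimum covariance determinant estimator \cite{Rou85} returns the mean and covariance of the $h$ points whose covariance has the smallest determinant. It can be computed by trying at most $2^N$ subsets.

The selected subset contains $d+1$ affinely independent clean points, so the inverse of its covariance is bounded. Its determinant is at most that of a clean subset, so it is bounded as well. Hence the covariance is bounded. The mean is within a bounded distance of a clean point. Thus \eqref{eq:resist} holds for every $\eps\le(N-d-1)/(2N)$.

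\paragraph{An efficient estimator.} The following is a deterministic form of the resampling method of \cite{RL87}. Split the sample into $\lfloor N/(d+1)\rfloor$ groups of $d+1$ points. For each affinely independent group, rescale its covariance ellipsoid about its mean until it just covers $h$ points. Return the center and shape of the ellipsoid with the least volume.

If there are fewer outliers than groups, some group is clean, so the least volume is bounded. The selected ellipsoid contains $d+1$ clean points, and the previous argument applies. So a fraction of about $1/(d+1)$ is attainable in polynomial time when $N\gg d$.

\paragraph{Why a bound on the bias is needed.} Express the sample in barycentric coordinates with respect to its first affine basis. If these coordinates take more than $2^N$ bits, return the minimum covariance determinant estimate. Otherwise return the sample mean. This rule is equivariant, and its running time is polynomial in the length of its input.

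For a fixed $X$, only finitely many contaminations fall in the second case, because the retained points and the barycentric coordinates determine the outliers. The rule therefore has a breakdown point close to $1/2$, although it is the sample mean on every input of reasonable length. Condition \eqref{eq:resist} excludes this kind of padding.

\section{Concluding remarks}

Our results leave a gap in the dependence on the dimension. Polynomial time suffices for a fraction of about $1/d$, whereas Theorem~\ref{thm:main} excludes $d^{-c/\log\log d}$. We expect that $d^{-1+\eta}$ is impossible for every $\eta>0$, but our reduction does not show this. Also, part (a) treats sample sizes proportional to $d$. For larger polynomial sample sizes we rely on the stronger assumption in part (b).

The clean samples in our reduction are in general position, but we bound the widths of their simplices from below only by $2^{-\poly(N)}$. We do not know whether NP-hardness persists when the clean data satisfy a small ball condition with absolute constants. Such a result would show that efficient algorithms need certifiable forms of the conditions that suffice statistically. In particular, we do not address the computational question of \cite{MZ23} for exactly Gaussian data, where a positive breakdown point is attainable and the issue is the optimal dependence on $\eps$.

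{\footnotesize
\begin{thebibliography}{BGLR25}

\bibitem[AK95]{AK95} E. Amaldi and V. Kann. The complexity and approximability of finding maximum feasible subsystems of linear relations. \emph{Theoretical Computer Science}, 147, 1995.

\bibitem[AK14]{AK14} P. Austrin and S. Khot. A simple deterministic reduction for the gap minimum distance of code problem. \emph{IEEE Transactions on Information Theory}, 60, 2014.

\bibitem[Ber06]{Ber06} T. Bernholt. Robust estimators are hard to compute. Technical report, Universit\"at Dortmund, 2006.

\bibitem[BGLR25]{BGLR25} V. Bhattiprolu, V. Guruswami, E. Lee, and X. Ren. Inapproximability of finding sparse vectors in codes, subspaces, and lattices. In \emph{FOCS}, 2025.

\bibitem[CF96]{CF96} R. Curto and L. Fialkow. Solution of the truncated complex moment problem for flat data. \emph{Memoirs of the American Mathematical Society}, 119, 1996.

\bibitem[DE03]{DE03} D. Donoho and M. Elad. Optimally sparse representation in general (nonorthogonal) dictionaries via $\ell^1$ minimization. \emph{Proceedings of the National Academy of Sciences}, 100, 2003.

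\bibitem[DH83]{DH83} D. Donoho and P. Huber. The notion of breakdown point. In \emph{A Festschrift for Erich L. Lehmann}, 1983.

\bibitem[DKK+16]{DKK16} I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, and A. Stewart. Robust estimators in high dimensions without the computational intractability. In \emph{FOCS}, 2016.

\bibitem[DKS17]{DKS17} I. Diakonikolas, D. Kane, and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In \emph{FOCS}, 2017.

\bibitem[DMS03]{DMS03} I. Dumer, D. Micciancio, and M. Sudan. Hardness of approximating the minimum distance of a linear code. \emph{IEEE Transactions on Information Theory}, 49, 2003.

\bibitem[Don82]{Don82} D. Donoho. Breakdown properties of multivariate location estimators. Ph.D. qualifying paper, Harvard University, 1982.

\bibitem[GR09]{GR09} V. Guruswami and P. Raghavendra. Hardness of solving sparse overdetermined linear systems: a 3-query PCP over integers. \emph{ACM Transactions on Computation Theory}, 1, 2009.

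\bibitem[GRT26]{GRT26} V. Guruswami, X. Ren, and S. Tang. Strong inapproximability for a promise rank problem. Preprint, 2026.

\bibitem[Ham71]{Ham71} F. Hampel. A general qualitative definition of robustness. \emph{The Annals of Mathematical Statistics}, 42, 1971.

\bibitem[HL19]{HL19} S. Hopkins and J. Li. How hard is robust mean estimation? In \emph{COLT}, 2019.

\bibitem[HM13]{HM13} M. Hardt and A. Moitra. Algorithms and hardness for robust subspace recovery. In \emph{COLT}, 2013.

\bibitem[HO02]{HO02} D. Hawkins and D. Olive. Inconsistency of resampling algorithms for high-breakdown regression estimators and a new algorithm. \emph{Journal of the American Statistical Association}, 97, 2002.

\bibitem[Hub64]{Hub64} P. Huber. Robust estimation of a location parameter. \emph{The Annals of Mathematical Statistics}, 35, 1964.

\bibitem[Kha95]{Kha95} L. Khachiyan. On the complexity of approximating extremal determinants in matrices. \emph{Journal of Complexity}, 11, 1995.

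\bibitem[LLL82]{LLL82} A. Lenstra, H. Lenstra, and L. Lov\'asz. Factoring polynomials with rational coefficients. \emph{Mathematische Annalen}, 261, 1982.

\bibitem[Mar76]{Mar76} R. Maronna. Robust M-estimators of multivariate location and scatter. \emph{The Annals of Statistics}, 4, 1976.

\bibitem[Mic01]{Mic01} D. Micciancio. The shortest vector in a lattice is hard to approximate to within some constant. \emph{SIAM Journal on Computing}, 30, 2001.

\bibitem[MVV87]{MVV87} K. Mulmuley, U. Vazirani, and V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica}, 7, 1987.

\bibitem[MZ23]{MZ23} A. Minasyan and N. Zhivotovskiy. Statistically optimal robust mean and covariance estimation for anisotropic Gaussians. arXiv:2301.09024, 2023.

\bibitem[Odl88]{Odl88} A. Odlyzko. On subspaces spanned by random selections of $\pm1$ vectors. \emph{Journal of Combinatorial Theory, Series A}, 47, 1988.

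\bibitem[RL87]{RL87} P. Rousseeuw and A. Leroy. \emph{Robust Regression and Outlier Detection}. Wiley, 1987.

\bibitem[Rou84]{Rou84} P. Rousseeuw. Least median of squares regression. \emph{Journal of the American Statistical Association}, 79, 1984.

\bibitem[Rou85]{Rou85} P. Rousseeuw. Multivariate estimation with high breakdown point. In \emph{Mathematical Statistics and Applications, Vol. B}, 1985.

\bibitem[Sta81]{Sta81} W. Stahel. Breakdown of covariance estimators. Research report 31, ETH Z\"urich, 1981.

\bibitem[VV86]{VV86} L. Valiant and V. Vazirani. NP is as easy as detecting unique solutions. \emph{Theoretical Computer Science}, 47, 1986.

\end{thebibliography}
}
\end{document}
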